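\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\newcommand{\bA}{\mathbb A}
\newcommand{\bC}{\mathbb C}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cW}{\mathcal W}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\orb}{\mathbf O}
\newcommand{\Fb}{\overline F_v}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\WF}{WF}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\gr}{gr}

\newtheorem{thm}{Theorem}
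\numberwithin{thm}{subsection}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{mainresult}{Main Result}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\title[Local ranks on compact Shimura varieties]{Singular automorphic forms and equality of local ranks on compact Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In 1981, Howe proved that the local components of an automorphic representation of a symplectic group all have the same rank. Thus the weight of a singular Siegel modular form controls the size of the associated representation at every prime. The theorem has since been extended to many classical and exceptional groups, by means of Fourier expansions along rational unipotent subgroups.

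Anisotropic groups have no such subgroups. We prove the equality of local ranks for holomorphic automorphic representations of all simply connected simple groups of Hermitian type, including the anisotropic ones and those of type $E_6$ and $E_7$. There is no condition on the prime, the level, or the weight. The proof uses a Serre--Tate expansion at a CM point, which we construct on the generic fiber. Its exponents record both the action of differential operators and the action of a $p$-adic unipotent group. As applications, we compare the ranks at different real places, show that minimality passes between real and finite places on exceptional Shimura varieties, and prove a vanishing theorem for forms of singular weight.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Motivation and context}

\subsubsection{Singular forms and Howe's theorem}
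A Siegel modular form of degree $n$ is \emph{singular} if its Fourier expansion involves only matrices of rank less than $n$. For scalar-valued forms, H.~Resnikoff and E.~Freitag showed that this happens exactly in the weights $r/2$ with $r<n$, and that $r$ is then the largest rank that occurs (see \cite{Fre}). R.~Howe placed this phenomenon in representation theory \cite{Howe}. He attached a rank to a representation of a local symplectic group by restricting it to the unipotent radical $N$ of the Siegel parabolic. He then proved that all local components of an automorphic representation have the same rank.

Howe's theorem was extended to the other classical groups by J.-S.~Li \cite{Li97}, and to groups attached to Jordan algebras by T.~Kobayashi and G.~Savin \cite[Theorem 9.4]{KS}. M.~Bardestani and H.~Salmasian gave a uniform treatment of simple groups whose highest root is defined over $\bQ$ \cite{BS}. The case of rank one is the rigidity of minimal representations \cite{GS}: if one local component is minimal, then so are the others.

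\subsubsection{The problem for compact quotients}
These proofs compare each local rank with a global one, defined by integration over $N(F)\backslash N(\bA)$. If the group is anisotropic, there is no global $N$. The local ranks still make sense, and singular forms on compact quotients do exist, for instance among the theta series of \cite{And}. It is therefore natural to ask whether the local ranks still agree.

For classical groups, the trace formula gives information in this direction. It underlies Clozel's vanishing theorem \cite{Clo}, and the theorems of N.~Bergeron, J.~Millson, and C.~Moeglin that identify certain cohomology classes of low degree with theta lifts \cite{BMM1, BMM2}. To our knowledge, however, the equality of ranks was not known for anisotropic groups. Many singular representations are not cohomological, and the exceptional groups lie outside the scope of those methods. We settle the question for holomorphic representations.

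\subsection{Main results and their relation to earlier work}\label{sec-main}

Let $G$ be an absolutely almost simple, simply connected group over a totally real field $F$. Assume that $G$ is compact or of Hermitian type at each real place, and that the set $\Sigma$ of noncompact real places is not empty. Let $\pi$ be an automorphic representation of $G$ generated by a holomorphic form of any (vector) weight.

For $\sigma\in\Sigma$, the lowest weight module $\pi_\sigma$ has a rank $\rk\pi_\sigma$, which lies between $0$ and the real rank $\rho_\sigma$ of $G(F_\sigma)$. It is \emph{singular} if $\rk\pi_\sigma<\rho_\sigma$. At a finite place $v$, the role of the group of symmetric $j\times j$ matrices is played by abelian unipotent subgroups $N\subset G(F_v)$, which we call \emph{of type} $(\sigma,j)$. Restriction to $N$ defines Howe's rank $\rk_N\pi_v\in\{0,\dots,j\}$. The definitions are in Section \ref{sec-background}.

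\subsubsection{Three main results}

\begin{mainresult}[Corollary \ref{cor-howe}]\label{MR1}
Let $\sigma\in\Sigma$, let $v$ be any finite place, and let $N\subset G(F_v)$ be of type $(\sigma,j)$. Then
\[
\rk_N\pi_v=\min(j,\rk\pi_\sigma).
\]
In particular, for $j=\rho_\sigma$ the two ranks are equal.
\end{mainresult}

\begin{mainresult}[summary of Corollaries \ref{cor-real} and \ref{cor-wf}]\label{MR2}
Outside type $D$, the ranks of $\pi$ at two real places with the same positive real rank are equal. If $G$ is of type $E_6$ or $E_7$ and $v\nmid 2$ is a place where $G$ is quasi-split, then $\pi_v$ is minimal if and only if $\pi_\sigma$ is minimal.
\end{mainresult}

\begin{mainresult}[summary of Corollary \ref{cor-vanish}]\label{MR3}
Suppose that $G$ is anisotropic, $G(F_\sigma)\cong \mathrm{SU}(a_+,a_-)$, and $G(F_v)\cong\mathrm{SL}_m(D)$ for a division algebra $D$ of index $d$. If $0<r<\min(a_+,a_-,d\lfloor m/2\rfloor)$ and $d\nmid r$, then there is no nonzero holomorphic automorphic form, of any level, with scalar weight $r$ at $\sigma$.
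\end{mainresult}

All three follow from Theorem \ref{thm-main}, which applies to the top weight space of any cocharacter of $G$ over $F_v$.

\subsubsection{Methods}
The proof has three ingredients.

\medskip
\noindent{\bf (1) Serre--Tate coordinates.} We choose a CM point whose stabilizer contains an element $\gamma\in G(F)$ that contracts $N$. A $p$-adic polydisc through this point is also contracted by $\gamma$. Comparing the two rates of contraction shows that the $p$-power level tower has monodromy in $N$ over the polydisc. Kummer theory then gives functions $q^Y$, indexed by the characters $Y$ of $N$.

\medskip
\noindent{\bf (2) Differential operators.} An automorphic form is a finite sum of terms $q^Yg_Y$, and the coefficients $g_Y$ can be made to converge on arbitrarily large polydiscs. On such a term, a constant coefficient operator $P$ acts approximately as multiplication by the value of $P$ at the exponent. So the differential equations of $\pi_\sigma$ constrain the characters of $N$ in $\pi_v$. A growth estimate for the $g_Y$ gives the converse.

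\medskip
\noindent{\bf (3) The geometric Sen morphism.} The exponent of $q^Y$ involves $p$-adic periods. We need to know that these do not change ranks. This follows from results of Liu--Zhu, Diao--Lan--Liu--Zhu, and Rodr\'iguez Camargo \cite{LZ, DLLZ, RC1, RC2}.

\medskip
The action of differential operators in Serre--Tate coordinates goes back to Katz \cite{Katz}. On unitary Shimura varieties at split primes, Serre--Tate expansions were used in place of $q$-expansions in \cite{CEFMV}. In the same setting, Eischen, Fintzen, Mantovan, and Varma showed that differential operators multiply the coefficients by polynomials in the minors of the exponent \cite{EFMV}; Theorem \ref{thm-exp}(2) is the analogue of their formula. Linearizing the Hecke stabilizer of a point is a technique of Chai and Hida \cite{Chai, Hida}.

The closest work to our Section \ref{sec-local} is that of Graham, van Hoften, and S.~Howe \cite{GHH}. For Shimura varieties of Hodge type at odd unramified primes, they construct one algebra action on the $\mu$-ordinary Igusa variety that contains both Maass--Shimura operators and unipotent Hecke operators. Theorem \ref{thm-exp} is a local counterpart of that compatibility. Our construction uses no integral model and no abelian varieties, so it applies to every group and every prime.

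\begin{rmk}
Holomorphy is essential to the argument, and we prove nothing about other automorphic representations. We also do not address whether singular forms on compact quotients are theta series.
\end{rmk}

\subsection{Structure of the paper}
Section \ref{sec-background} defines the local ranks. Section \ref{sec-diff} collects what we need about automorphic forms as algebraic and $p$-adic objects. In Section \ref{sec-local} we construct the Serre--Tate expansion. Section \ref{sec-ranks} proves the equality of ranks, and Section \ref{sec-appl} contains the applications.

\subsection{Notation and conventions}
Throughout, $F$, $G$, and $\Sigma$ are as in Section \ref{sec-main}. We write $\bA$ and $\bA_f$ for the adeles and finite adeles of $F$, $\fg$ for the Lie algebra of $G$, and $\langle\ ,\ \rangle$ for its Killing form. The group $G_\infty=G(F\otimes\bR)$ is connected. By strong approximation, $G(F)G_\infty$ is dense in $G(\bA)$, and so is $G(F)G(F_v)$ whenever $G(F_v)$ is not compact.

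For a prime $p$, we put $G_p=\prod_{w\mid p}G(F_w)$ and $\fg_p=\fg\otimes_\bQ\bQ_p$. A compact open subgroup of $G(\bA_f)$ is called \emph{small} if it is neat and its image in the adjoint group lies in a neat compact open subgroup. An \emph{automorphic representation} is an irreducible submodule $\pi=\pi_\infty\otimes\pi_f$ of the space of automorphic forms. For an element $Y$ of a Lie algebra, $\delta(Y)$ denotes the rank of the linear map $\ad Y$.

\section{Background and setup}\label{sec-background}

\subsection{Ranks at real places}\label{sec-realrank}
Fix an invariant complex structure on the symmetric space $\cD$ of $G_\infty$, and a point $x\in\cD$ with stabilizer $K_\infty$. For $\sigma\in\Sigma$ we have
\[
\fg_\sigma:=\fg\otimes_{F,\sigma}\bC=\fp_\sigma^-\oplus\fk_\sigma\oplus\fp_\sigma^+ .
\]
The summands are the spaces of weight $-1,0,1$ for a cocharacter $\mu_\sigma$ of the adjoint group. Put $\fp^\pm=\bigoplus_\sigma\fp_\sigma^\pm$, so that $\fp^+$ is the holomorphic tangent space at $x$.

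Let $\beta_1,\dots,\beta_{\rho_\sigma}$ be Harish-Chandra's strongly orthogonal roots in $\fp^+_\sigma$, with root vectors $e_{\beta_i}$. The complexification of $K_\infty$ has $\rho_\sigma+1$ orbits on $\fp^+_\sigma$. They are represented by the elements $e_s=e_{\beta_1}+\dots+e_{\beta_s}$ for $0\le s\le\rho_\sigma$, and each lies in the closure of the next \cite{RRS}. The same holds for $\fp_\sigma^-$, with the roots $-\beta_i$. Elements of the $s$-th orbit are said to have \emph{rank} $s$. For a subspace $V$ of $\fp^\pm_\sigma$, we write $V_{\le s}$ for its closed subvariety of elements of rank at most $s$.

Let $\orb_{\sigma,s}\subset\fg_\sigma$ be the adjoint orbit of $e_s$. It contains all elements of rank $s$ in $\fp^\pm_\sigma$, and its dimension is twice that of the $s$-th orbit in $\fp^+_\sigma$ \cite{KR}. These dimensions increase strictly with $s$. Hence
\begin{equation}\label{eq-delta}
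\text{the rank of $Y\in\fp^\pm_\sigma$ is determined by $\delta(Y)$.}
\end{equation}

\begin{defn}
An automorphic representation $\pi$ is \emph{holomorphic} if $\pi_\infty$ contains a nonzero, finite-dimensional, $K_\infty$-stable subspace $W$ killed by $\fp^-$. In this case $\pi_\infty=\Sym(\fp^+)W$. View $\Sym(\fp_\sigma^+)$ as the ring of polynomial functions on $\fp_\sigma^-$. The annihilator of $\pi_\infty$ in this ring has zero set $\fp^-_{\sigma,\le r}$ for a unique $r\in\{0,\dots,\rho_\sigma\}$, and we put $\rk\pi_\sigma=r$.
\end{defn}

The rank does not depend on $x$, since right translation by $G_\infty$ moves the base point. For a Siegel modular form in $\pi$, the inequality $\rk\pi_\sigma\le r$ says that the minors of size $r+1$ of the matrix of partial derivatives act nilpotently. This holds exactly when all its Fourier indices have rank at most $r$.

\subsection{Ranks at finite places}\label{sec-finiterank}
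Let $v$ be a place above $p$, and let $\nu$ be a nontrivial cocharacter of $G$ defined over $F_v$. Let $M_\nu$ be its centralizer and $\kappa>0$ its largest weight on $\fg\otimes F_v$. Denote by $\fn$ and $\fn^-$ the spaces of weight $\kappa$ and $-\kappa$. The group $N=\exp\fn$ is abelian, and we identify it with $\fn$. A \emph{lattice} in $N$ means a compact open subgroup.

Fix a character $\psi:\bQ_p\to\bC^\times$ with kernel $\bZ_p$. The smooth characters of $N$ are
\[
\psi_Y(X)=\psi\bigl(\Tr_{F_v/\bQ_p}\langle Y,X\rangle\bigr),\qquad Y\in\fn^- .
\]
Let $\spec_N\pi_v$ be the set of $Y\in\fn^-$ for which the twisted coinvariants $(\pi_v)_{N,\psi_Y}$ are nonzero. It is stable under $M_\nu(F_v)$.

\begin{lem}\label{lem-spec}
Let $\Lambda\subset N$ be a lattice. A character of $\Lambda$ occurs in $\pi_v$ if and only if it is the restriction of $\psi_Y$ for some $Y\in\spec_N\pi_v$.
\end{lem}

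\begin{proof}
A vector has zero image in $(\pi_v)_{N,\psi_Y}$ exactly when its $\psi_Y$-average over some lattice vanishes. So averaging a vector with nonzero image gives a nonzero eigenvector for $\Lambda$.

Conversely, let $u_0\ne0$ be an eigenvector for $\Lambda$. Choose inductively a nonzero eigencomponent $u_n$ of $u_{n-1}$ for $p^{-n}\Lambda$. The characters of the $u_n$ glue to a character $\psi_Y$ of $N$, and no $\psi_Y$-average of $u_0$ vanishes.
\end{proof}

For $\sigma\in\Sigma$, a \emph{comparison isomorphism} is a field isomorphism $\iota:\bC\to\Fb$ such that $\iota\circ\sigma$ is the inclusion of $F$ in $F_v$. Such isomorphisms always exist, and they identify $\fg_\sigma$ with $\fg\otimes\Fb$.

For $1\le j\le\rho_\sigma$, let $\nu_j=\beta_1^\vee+\dots+\beta_j^\vee$. This is the Jacobson--Morozov cocharacter of $e_j$. By the description of the restricted roots in \cite{Moore}, its largest weight is $2$, and its weight $2$ space lies in $\fp_\sigma^+$. The element $e_j$ is generic in that space. So the ranks that occur there are $0,\dots,j$, and likewise in weight $-2$.

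\begin{defn}
The group $N$ is \emph{of type} $(\sigma,j)$ if $\nu$ is conjugate over $\Fb$ to $\iota\nu_j$ for some comparison isomorphism $\iota$. Elements of $\fn^-$ then have a well-defined rank, by \eqref{eq-delta}, and we put
\[
\rk_N\pi_v=\max\{\rk Y: Y\in\spec_N\pi_v\}.
\]
\end{defn}

For $j=\rho_\sigma$, the space $\fn\otimes\Fb$ is the following Jordan algebra, with its usual notion of rank.
\[
\begin{array}{l|c|l}
G(F_\sigma),\text{ up to isogeny} & \rho=\rho_\sigma & \fn\otimes\Fb\\ \hline
\mathrm{SU}(a_+,a_-) & \min(a_+,a_-) & \rho\times\rho\text{ matrices}\\
\mathrm{Sp}_{2n}(\bR) & n & \text{symmetric }\rho\times\rho\text{ matrices}\\
\mathrm{SO}^*(2n) & \lfloor n/2\rfloor & \text{alternating }2\rho\times2\rho\text{ matrices}\\
\mathrm{SO}(2,n) & 2 & \text{a quadratic space of dimension }n\\
E_{6(-14)} & 2 & \text{a quadratic space of dimension }8\\
E_{7(-25)} & 3 & \text{the exceptional Jordan algebra}
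\end{array}
\]

\begin{rmk}\label{rmk-exist}
Subgroups of all types exist when $G$ splits over $F_v$. Outside type $D$, the orbit $\orb_{\sigma,j}$ is stable under all automorphisms of $\fg_\sigma$ and does not depend on the Hermitian real form. (In type $A$ it consists of the matrices of rank $j$ and square zero. In type $E_6$ it is $A_1$ or $2A_1$. The remaining types have one Hermitian form and no outer automorphisms.) The conjugacy class of $\iota\nu_j$ is then Galois stable, so subgroups of all types exist whenever $G$ is quasi-split over $F_v$.
\end{rmk}

\section{Differential operators}\label{sec-diff}
From now on $\pi$ is a holomorphic automorphic representation.

\subsection{Automorphic forms as regular functions}\label{sec-regular}
Let $Q\subset G(F\otimes\bC)$ be the parabolic subgroup with Lie algebra $(\Lie K_\infty)_\bC\oplus\fp^-$. The set $\cE=G_\infty Q$ is open in $G(F\otimes\bC)$, and $\cE/Q=\cD$. For a small subgroup $K$, put
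\[
\Gamma_K=G(F)\cap K,\qquad X_K=\Gamma_K\backslash\cD,\qquad E_K=\Gamma_K\backslash\cE .
\]
Then $X_K$ is a finite \'etale cover of a connected component of a Shimura variety for $\mathrm{Res}_{F/\bQ}G^{\mathrm{ad}}$. We use the following standard facts \cite{Mil88}, \cite[Chapter III]{Mil90}, \cite{Mum, Har89, Har90}.

\begin{enumerate}
\item The map $E_K\to X_K$ is an algebraic $Q$-torsor. The transition maps in $K$ are finite \'etale, and left translations by $G(F)$ are algebraic.
\item The left-invariant holomorphic vector fields on $\cE$ descend to algebraic vector fields on $E_K$. Indeed, $E_K$ is the reduction of the standard principal bundle defined by the Hodge filtration, and the flat connection restricts on $E_K$ to the Maurer--Cartan form.
\item For $u\in\pi_f^K$, the function $g\mapsto\bigl(w\mapsto(w\otimes u)(g)\bigr)$ on $G_\infty$ extends to a $Q$-equivariant holomorphic map $\cE\to W^*$. This is a section $f_u$ of an automorphic vector bundle $\cW$ on $X_K$. It extends to the canonical extension of $\cW$ over a smooth projective toroidal compactification, and so is algebraic. Canonical extensions are compatible with pullback by transition maps and by translations, after refining the compactification.
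\end{enumerate}

Since $\pi_\infty=\Sym(\fp^+)W$, every $\phi\in\pi^K$ is a regular function on $E_K$, and $\fp^+$ acts by commuting algebraic vector fields. These are the Maass--Shimura operators, in the form also used in \cite{GHH}. For a subspace $J^+\subset\fp^+$, define a formal power series on $J^+$ by
\[
\phi^\natural(z)=\sum_{k\ge0}\frac{(z^k\phi)(1)}{k!}.
\]
If $P\in\Sym(J^+)$, then $(P\phi)^\natural=P(\partial)\phi^\natural$. Suppose $t\in G(F)$ fixes $x$ and normalizes $J^+$. The automorphy of $\phi$ gives $(\pi(t)\phi)(g)=\phi(t^{-1}gt)$ for $g\in G_\infty$, where $t$ acts at all places. Hence
\begin{equation}\label{eq-conj}
(\pi(t)\phi)^\natural(z)=\phi^\natural(\Ad(t)^{-1}z).
\end{equation}

Now let $K=K^pK_p$. By strong approximation, the varieties $X_{K^pK_p'}$ with $K'_p\subset K_p$ form a $K_p$-torsor over $X_K$. We call it the \emph{$p$-tower}, and use the same name for its pullback to $E_K$. The action of $K_p$ on functions on the $p$-tower extends its action on $\pi^{K^p}$.

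\subsection{A $p$-adic norm}
Fix an isomorphism $\iota:\bC\to\overline\bQ_p$. We use it to regard the varieties above as rigid spaces over $\bC_p$, and $\pi$ as a $\overline\bQ_p$-vector space. Fix a non-archimedean norm on $W$.

\begin{lem}\label{lem-norm}
Let $\gamma\in G(F)$ be an element whose prime-to-$p$ component lies in $K^p$, and let $\gamma_f$ be its image in $G(\bA_f)$. There is a non-archimedean norm on $\pi_f^{K^p}$ with the following properties.
\begin{enumerate}
\item The group $K_p$ acts by isometries, and $\gamma_f$ acts by a bounded operator.
\item Let $B\to E_K$ be a morphism from an affinoid. There is a constant $c$ such that $|w\otimes u|\le c\|w\|\|u\|$ on the pullback of the $p$-tower to $B$, for all $w\in W$ and $u\in\pi_f^{K^p}$.
\end{enumerate}
\end{lem}

\begin{proof}
Call a metric on a vector bundle over a proper rigid space \emph{bounded} if, on each member of a finite trivializing affinoid cover, it is within constant factors of the standard metric. Bounded metrics exist, pull back to bounded metrics, and are unique up to bounded factors.

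Choose one on the canonical extension of $\cW$ over a compactification of $X_K$, and pull it back to the $p$-tower. Let $\|u\|$ be the supremum of $|f_u|$ over $\bC_p$-points. It is finite, because $f_u$ extends to a proper variety, and it is invariant under $K_p$. Part (2) holds because $B\to E_K$ trivializes $\cW$ over the quasi-compact space $B$.

Put $K'=K\cap\gamma K\gamma^{-1}$. The projection and translation by $\gamma^{-1}$ give two maps $X_{K'}\to X_K$, and both extend to a suitable compactification of $X_{K'}$. The two pullbacks of our metric are bounded metrics on the same bundle. So they differ by a bounded factor, and the same bound holds on every cover of $X_{K'}$. Since $f_{\gamma_fu}(g)=f_u(\gamma^{-1}g)$, the operator $\gamma_f$ is bounded.
\end{proof}

\subsection{The geometric Sen morphism}\label{sec-sen}
Trivialize $\bZ_p(1)$ by the roots of unity $\iota\psi(p^{-k})$. Let $S$ be a smooth rigid space over $\bC_p$, and let $\widetilde S\to S$ be a pro-\'etale torsor under a compact $p$-adic Lie group $H$. At a point of $\widetilde S$ above $y\in S(\bC_p)$, the geometric Sen morphism is a linear map
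\[
\theta:T_yS\longrightarrow\Lie H\otimes_{\bQ_p}\bC_p .
\]

\begin{thm}[\cite{RC1, RC2, LZ, DLLZ}]\label{thm-sen}\leavevmode
\begin{enumerate}
\item The map $\theta$ is functorial for morphisms of torsors that are equivariant along a homomorphism $H\to H'$.
\item For the $\bZ_p(1)^d$-torsor of $p$-power roots of the coordinates $q_1,\dots,q_d$ on a torus, $\theta=\pm(d\log q_1,\dots,d\log q_d)$.
\item For the $p$-tower over $X_K$, and $z\in T_xX_K=\fp^+\otimes_\iota\bC_p$, the element $\theta(z)\in\fg_p\otimes\bC_p$ satisfies $\delta(\theta(z))=\delta(z)$.
\end{enumerate}
\end{thm}

Part (1) is \cite[Theorem 1.0.4]{RC1}, and (2) is the definition of $\theta$ in a toric chart. Part (3) is contained in the description of $\theta$ by the Kodaira--Spencer map \cite[Theorem 1.1.4]{RC2}; we recall the reason. The local system $\mathbb L$ attached to the adjoint representation is de Rham \cite[Theorem 1.2]{LZ}. The associated filtered connection is the automorphic one, $(\mathcal V,\nabla)$, by \cite[Theorem 5.3.1]{DLLZ}. This gives an isomorphism $\mathbb L\otimes\cO\bC\cong\gr\mathcal V\otimes\cO\bC$ over the Hodge--Tate period sheaf, under which $\ad\theta$ corresponds to $\pm\gr\nabla$. At $x$, the endomorphism $\gr\nabla_z$ is $\ad z$. So $\ad\theta(z)$ and $\ad z$ have the same rank.

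\section{Localization at a CM point}\label{sec-local}

Fix $\sigma\in\Sigma$, a place $v\mid p$, and a cocharacter $\nu$ as in Section \ref{sec-finiterank}. Let $\iota$ be a comparison isomorphism. In this section we assume the following.
\begin{equation}\label{eq-CM}
\parbox{0.82\textwidth}{There is a maximal torus $T$ of $G$, defined over $F$, such that $T(F\otimes\bR)\subset K_\infty$ and $\nu$ takes values in $T_{F_v}$.}
\end{equation}
Lemma \ref{lem-reduce} will show that this is no loss of generality. We identify $\bC$ with $\Fb\subset\bC_p$ by $\iota$, and put
\[
J^+=(\fn\otimes_{F_v}\Fb)\cap\fp_\sigma^+,\qquad J^-=(\fn^-\otimes_{F_v}\Fb)\cap\fp_\sigma^- .
\]
These are sums of root spaces of $T$, dual to each other under the Killing form. For $Y\in\fn^-$, let $Y_J$ be its projection to $J^-$ along the other root spaces. We assume $J^+\neq0$.

A \emph{polydisc} is a subset $B=\{\sum z_\alpha e_\alpha:|z_\alpha|\le R_\alpha\}$ of $J^+\otimes\bC_p$, where the $e_\alpha$ are root vectors and $R_\alpha\in|\bC_p^\times|$. We write $\|\cdot\|_B$ for the supremum norm on $\cO(B)$, and $tB$ for $\Ad(t)B$ when $t\in T(F)$.

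\subsection{A contracting Hecke operator}\label{sec-gamma}
Fix a small subgroup $K=K^pK_p$. Choose a faithful algebraic representation of $G_p$ over $\bQ_p$ and a lattice in it, and let $\|\cdot\|$ be the operator norm. Put
\[
K(k)=\{g\in K_p:\|g-1\|\le|p|^k\}.
\]
After shrinking $K_p$, we may assume $K_p=K(2)$.

Let $T^c$ be the maximal compact subgroup of $T(\bA_f)$. The group $T(F)\backslash T(\bA_f)/T^c$ is finite. So there are $h\ge1$ and $\gamma\in T(F)$ with $\gamma_f\in\nu(p)^hT^c$. Replacing $\gamma$ by a power, we may assume that its prime-to-$p$ component lies in $K^p$. Put $b=h\kappa$. Then
\begin{equation}\label{eq-eig}
\parbox{0.82\textwidth}{the eigenvalues of $\Ad\gamma$ have absolute value $|p|^b$ on $\fn$, and absolute value at least $|p|^{b-1}$ on a stable complement of $\fn$ in $\fg_p$.}
\end{equation}
The complement is the sum of the other weight spaces of $\nu$ and the $\fg\otimes F_w$ for $w\mid p$, $w\neq v$. In particular, $\gamma B=p^bB$ for every polydisc $B$.

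\subsection{Local monodromy}\label{sec-mono}
The commuting vector fields in $J^+$ have a formal flow $z\mapsto\exp z$ starting at $1\in E_K$. It converges on every sufficiently small polydisc $B$, because derivations of an affinoid algebra are bounded and $|k!|\ge|p|^k$.

Pull the $p$-tower back along the resulting map $B\to E_K$, and let $\widetilde B$ be the connected component through the point $1$. Let $H(B)\subset K_p$ be its stabilizer, so that $\widetilde B\to B$ is an $H(B)$-torsor. Let $\cA(B)$ be the union of the rings of functions on the finite layers of $\widetilde B$. Taylor expansion at $1$ embeds $\cA(B)$ in the ring of formal power series on $J^+\otimes\bC_p$. These objects have the following properties.

\begin{enumerate}
\item[(M1)] The map $\phi\mapsto\phi^\natural$ is an $H(B)$-equivariant map $\pi^{K^p}\to\cA(B)$.
\item[(M2)] If $B'\subset B$, then $H(B')\subset H(B)$, and $\cA(B)\subset\cA(B')$ equivariantly.
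\item[(M3)] Let $t\in T(F)$. For all sufficiently small $B$ we have $H(tB)=tH(B)t^{-1}$, and $f\mapsto f\circ\Ad(t)^{-1}$ is a compatible isomorphism $\cA(B)\to\cA(tB)$.
\end{enumerate}

The first two follow from the definitions. For (M3), note that $\widetilde B$ and $H(B)$ do not change when $K$ is replaced by a smaller subgroup $K'$, provided the flow to $E_{K'}$ converges on $B$. So for small polydiscs they may be computed with either $K$ or $tKt^{-1}$. Conjugation by $t$ is an algebraic isomorphism between the $p$-towers over $E_K$ and $E_{tKt^{-1}}$. It fixes $1$, carries the vector field $z$ to $\Ad(t)z$, and intertwines $k\in K_p$ with $tkt^{-1}$. This proves (M3).

For the rest of Sections \ref{sec-mono} and \ref{sec-coord}, all polydiscs are small enough that the flow converges and (M3) holds for $t=\gamma$. Let
\[
U(B)=\{1+a: a\in\cO(B),\ a(0)=0,\ \|a\|_B<1\}.
\]
This is the group of units of $\cO(B)$ with constant term $1$.

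\begin{lem}\label{lem-kummer}
Let $\chi:H(B)\to\bC_p^\times$ be a continuous character with $\chi^{p^k}=1$. The eigenspace $\cA(B)^\chi$ is freely generated over $\cO(B)$ by an element $q$ with $q(0)=1$ and $q^{p^k}\in U(B)$. The element $q$ is unique up to $U(B)$. Moreover, $\chi$ is trivial on $H(p^{k+1}B)$.
\end{lem}

\begin{proof}
The eigenspaces for characters of finite order are invertible $\cO(B)$-modules, and multiplication identifies $\cA(B)^\chi\otimes\cA(B)^{\chi'}$ with $\cA(B)^{\chi\chi'}$. The Tate algebra $\cO(B)$ is factorial, so $\cA(B)^\chi$ has a generator $q$, which is a unit of $\cA(B)$. Normalize it by $q(0)=1$. Then $q^{p^k}=1+a\in U(B)$, and uniqueness is clear.

On $p^{k+1}B$ we have $\|a\|<|p|^{k+1}$. So $q=\exp(p^{-k}\log(1+a))$ converges there, and is therefore fixed by $H(p^{k+1}B)$.
\end{proof}

\begin{prop}\label{prop-mono}
The group $H(B)$ is contained in $N$.
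\end{prop}

\begin{proof}
Let $k_i=2^{i+1}$. We claim that
\[
H(p^{k_i+i}B)\subset K(k_i)\qquad(i\ge0).
\]
This is clear for $i=0$. The group $K(k_i)/K(k_{i+1})$ is abelian and killed by $p^{k_i}$. Lemma \ref{lem-kummer}, applied to its characters, gives the induction step.

Let $n_i=\lceil(k_i+i)/b\rceil$. By (M2) and (M3),
\[
\gamma^{n_i}H(B)\gamma^{-n_i}=H(p^{bn_i}B)\subset K(k_i).
\]
So for $g\in H(B)$, the element $X=\log g\in\fg_p$ satisfies
\[
\|\Ad(\gamma)^{n_i}X\|\le|p|^{k_i}\le|p|^{bn_i-i-b}.
\]
If $X\notin\fn$, then by \eqref{eq-eig} the left side is at least $c|p|^{(b-1)n_i}$ for some $c>0$. This is impossible, since $n_i-i\to\infty$.
\end{proof}

\subsection{Serre--Tate coordinates}\label{sec-coord}

\begin{prop}\label{prop-coord}
There is a linear automorphism $\Omega$ of $J^+\otimes\bC_p$, diagonal in the basis of root vectors, with the following properties.
\begin{enumerate}
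\item For all sufficiently small $B$ and all $Y\in\fn^-$, the power series
\[
q^Y(z):=\exp\langle Y,\Omega z\rangle
\]
generates $\cA(B)^{\psi_Y}$ over $\cO(B)$ and has absolute value $1$ on $\widetilde B$.
\item The transpose $\Omega^*$, an automorphism of $J^-\otimes\bC_p$, preserves ranks.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: a linear family of logarithms.} Fix $B$. For $Y\in\fn^-$, let $q_Y$ be a generator of $\cA(B)^{\psi_Y}$ as in Lemma \ref{lem-kummer}. Let $\cB$ be the Banach space of functions on $p^2B$ that vanish at $0$, and let $\cB_0$ be its closed ball of radius $|p|^2$. We have $\log U(B)\subset\cB_0$ and $\exp\cB_0\subset U(p^2B)$.

A power of $q_Y$ lies in $U(B)$, so $\log q_Y\in\cB$. The map $Y\mapsto\log q_Y$ is additive modulo $\cB_0$. It takes values in $\cB_0$ for $Y$ near $0$, where $\psi_Y$ is trivial on $H(B)$. Hence the limit
\[
\ell_Y=\lim_{k\to\infty}p^k\log q_{p^{-k}Y}
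\]
exists in $\cB$, is additive in $Y$, and satisfies $\ell_Y-\log q_Y\in\cB_0$. Being bounded near $0$, the map $Y\mapsto\ell_Y$ is continuous, and so $\bQ_p$-linear. The series $\exp\ell_Y$ is a unit multiple of $q_Y$ on $p^2B$. It therefore generates $\cA(B')^{\psi_Y}$ for every $B'\subset p^2B$. A power of it lies in $U(B')$, so it has absolute value $1$.

These properties characterize $\ell$. Indeed, suppose $\ell'$ is another linear family of series without constant term whose exponentials generate the eigenspaces on some $B'$. Then $\exp(\ell_Y-\ell'_Y)\in U(B')$ for all $Y$. So the linear family $\ell-\ell'$ is bounded on $p^2B'$, and must vanish.

\emph{Step 2: linearity in $z$.} The pairing $\Tr_{F_v/\bQ_p}\langle\ ,\ \rangle$ lets us view $\ell$ as a single power series $L(z)$ with values in $\fn\otimes_{\bQ_p}\bC_p$. By uniqueness and (M3),
\[
L(\Ad(t)z)=\Ad(t)L(z)\qquad\text{for all }t\in T(F).
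\]
Take $t=\gamma$ and compare terms of degree $k$. By \eqref{eq-eig}, the two sides scale them by numbers of absolute value $|p|^{bk}$ and $|p|^b$. So $L$ is linear.

The Lie algebra $\fg_p\otimes\bC_p$ is the sum of the $\fg\otimes_{F,\tau}\bC_p$ over the embeddings $\tau:F\to\bC_p$. The group $T(F)$ is Zariski dense in $\mathrm{Res}_{F/\bQ}T$, so it acts on the root lines of this sum by distinct characters. Hence $L$ maps each root line of $J^+$ into the same root line of the summand $\tau=\iota\sigma$. Thus $L$ is a diagonal endomorphism $\Omega$ of $J^+\otimes\bC_p$, and $\ell_Y(z)=\langle Y,\Omega z\rangle$. This proves (1).

\emph{Step 3: ranks.} Let $X_1,\dots,X_d$ be a $\bZ_p$-basis of $N\cap K_p$, and let $Y_1,\dots,Y_d\in\fn^-$ be the dual basis for the trace pairing. For small $B$, the $q^{Y_i}$ are units on $B$, and the $q^{p^{-k}Y_i}$ are compatible roots of them on $\widetilde B$. They define a map from $\widetilde B$ to the torsor of Theorem \ref{thm-sen}(2), equivariant along $H(B)\subset N\cap K_p\cong\bZ_p(1)^d$.

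Apply Theorem \ref{thm-sen}(1) to this map, and to the map from $\widetilde B$ to the $p$-tower over $X_K$. The derivative of $B\to X_K$ at $0$ is the inclusion $J^+\subset\fp^+$. So the Sen morphism of the $p$-tower satisfies
\[
\theta(z)=\pm\sum_i\ell_{Y_i}(z)X_i=\pm\Omega z\qquad(z\in J^+\otimes\bC_p).
\]
By Theorem \ref{thm-sen}(3), $\delta(\Omega z)=\delta(z)$. In particular $\Omega$ is invertible.

Let $\omega$ be a Chevalley involution of $\fg_\sigma$ with respect to $T$. It exchanges $J^+$ and $J^-$ and preserves $\delta$. Since $\Omega$ is diagonal, $\Omega^*=\omega\Omega\omega^{-1}$. So $\Omega^*$ preserves $\delta$, and (2) follows from \eqref{eq-delta}.
\end{proof}

\subsection{Serre--Tate expansions}\label{sec-exp}
Choose a lattice $\Lambda\subset N\cap K_p$ stable under $T^c$. Choose $B$ as in Proposition \ref{prop-coord} with $H(B)\subset\Lambda$; this is possible by Proposition \ref{prop-mono} and (M3). For $n\ge0$, put
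\[
\Lambda_n=\gamma^{-n}\Lambda\gamma^n=p^{-bn}\Lambda,\qquad B_n=\gamma^{-n}B=p^{-bn}B .
\]
For $Y\in\fn^-$, let $\Pi_{n,Y}$ be the projector of $\pi$ onto its $(\Lambda_n,\psi_Y)$-eigenspace. For $\phi\in\pi^{K^p}$, define a power series
\[
g_{n,Y}(\phi)=q^{-Y}\cdot(\Pi_{n,Y}\phi)^\natural .
\]
By Lemma \ref{lem-spec}, for each $n$ we obtain a finite sum
\begin{equation}\label{eq-expansion}
\phi^\natural=\sum_Y q^Y\,g_{n,Y}(\phi),
\end{equation}
in which $Y\in\spec_N\pi_v$ runs over representatives for the characters of $\Lambda_n$ that occur in $\phi$. We call \eqref{eq-expansion} the $n$-th \emph{Serre--Tate expansion} of $\phi$.

\begin{thm}\label{thm-exp}
Let $\phi\in\pi^{K^p}$, $n\ge0$, and $Y\in\fn^-$.
\begin{enumerate}
\item The series $g_{n,Y}(\phi)$ converges on $B_n$.
\item For $P\in\Sym(J^+)$, we have $g_{n,Y}(P\phi)=P(\Omega^*Y_J+\partial)\,g_{n,Y}(\phi)$.
\item There is a constant $A$ with the following property. For each $\phi\in W\otimes\pi_f^{K^p}$ there is $c_\phi$ such that $\|g_{n,Y}(\phi)\|_{B_n}\le c_\phi A^n$ for all $n$ and $Y$.
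\end{enumerate}
\end{thm}

\begin{proof}
Part (2) holds because $P$ commutes with $\Pi_{n,Y}$, and $q^Y$ is the exponential of the linear form $\Omega^*Y_J$.

For $n=0$, part (1) follows from (M1) and Proposition \ref{prop-coord}. In general, put $Y'=\Ad(\gamma)^nY$. Then $\pi(\gamma)^n\Pi_{n,Y}=\Pi_{0,Y'}\pi(\gamma)^n$ and $q^{Y'}(\Ad(\gamma)^nz)=q^Y(z)$. So \eqref{eq-conj} gives
\begin{equation}\label{eq-scale}
g_{n,Y}(\phi)(z)=g_{0,Y'}\bigl(\pi(\gamma)^n\phi\bigr)\bigl(\Ad(\gamma)^nz\bigr).
\end{equation}
The form $\pi(\gamma)^n\phi$ is again fixed by $K^p$, and $\Ad(\gamma)^n$ maps $B_n$ onto $B$. This proves (1).

For (3), we may assume $\phi=w\otimes u$. Let $\gamma_\infty\in K_\infty$ be the archimedean component of $\gamma$. Since $|q^{Y'}|=1$ on $\widetilde B$, equation \eqref{eq-scale} and Lemma \ref{lem-norm}(2) give
\[
\|g_{n,Y}(\phi)\|_{B_n}\le c\,\|\gamma_\infty^nw\|\cdot\|\Pi_{0,Y'}\gamma_f^nu\| .
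\]
Suppose $u$ is fixed by $p^a\Lambda$, with $a\ge0$. Then $\gamma_f^nu$ is fixed by $p^{a+bn}\Lambda$. On this vector, $\Pi_{0,Y'}$ is an average of $p^{(a+bn)d}$ elements of $K_p$, weighted by roots of unity, where $d=\dim_{\bQ_p}\fn$. So it increases the norm by a factor of at most $p^{(a+bn)d}$. By Lemma \ref{lem-norm}(1), we may take $A=p^{bd}\|\gamma_\infty\|\|\gamma_f\|$, where the norms are the operator norms on $W$ and $\pi_f^{K^p}$.
\end{proof}

\section{Main results on local ranks}\label{sec-ranks}

\subsection{Statement and reduction to a CM point}
We now drop assumption \eqref{eq-CM}. Let $\sigma\in\Sigma$, and let $v$, $\nu$, and $N$ be as in Section \ref{sec-finiterank}. Let $\mu'$ be a cocharacter of $G^{\mathrm{ad}}$ over $\Fb$ that commutes with $\nu$ and is conjugate to $\iota\mu_\sigma$ for some comparison isomorphism $\iota$. Let $J^-\subset\fn^-\otimes\Fb$ be the subspace of weight $-1$ for $\mu'$, and let $Y\mapsto Y_J$ be the projection onto it. Elements of $J^-$ have a well-defined rank, by \eqref{eq-delta}.

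\begin{thm}\label{thm-main}
Let $\pi$ be a holomorphic automorphic representation of $G$. Then
\[
\max\{\rk Y_J: Y\in\spec_N\pi_v\}=\max\{\rk Z: Z\in J^-,\ \rk Z\le\rk\pi_\sigma\}.
\]
\end{thm}

\begin{cor}\label{cor-howe}
If $N$ is of type $(\sigma,j)$, then $\rk_N\pi_v=\min(j,\rk\pi_\sigma)$.
\end{cor}

\begin{proof}
Choose $\mu'$ so that the pair $(\nu,\mu')$ is conjugate to $(\iota\nu_j,\iota\mu_\sigma)$. Then $J^-=\fn^-\otimes\Fb$, and the ranks that occur in $J^-$ are $0,\dots,j$.
\end{proof}

\begin{lem}\label{lem-reduce}
It suffices to prove Theorem \ref{thm-main} when \eqref{eq-CM} holds and $\mu'=\iota\mu_\sigma$.
\end{lem}

\begin{proof}
The left side of the equality does not change if $\spec_N\pi_v$ is replaced by its Zariski closure. This closure is stable under $M_\nu(\Fb)$, because $M_\nu(F_v)$ is Zariski dense in the connected group $M_\nu$. So we may conjugate $\mu'$ by $M_\nu(\Fb)$. We may therefore assume that there is a maximal $F_v$-torus $T_v$ of $M_\nu$ whose image in $G^{\mathrm{ad}}$ contains that of $\mu'$. This torus contains the image of $\nu$. We may also conjugate $(T_v,\nu,\mu')$ by $G(F_v)$.

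By \cite[Theorem 3.1 and Corollary 3.2]{PR}, $G$ has a maximal $F$-torus with prescribed conjugacy classes at any finite set of places, for which the image of the Galois group in the automorphism group of the root system contains the Weyl group. Choose such a torus $T$ that is compact at all real places and conjugate to $T_v$ at $v$. After conjugating, $T_{F_v}=T_v$. Take for $x$ the fixed point of $T(F\otimes\bR)$. Then \eqref{eq-CM} holds.

Now $\iota\mu_\sigma$ and $\mu'$ are conjugate cocharacters of the same maximal torus, so they differ by an element of the Weyl group. That element is induced by an automorphism of $\bC$ over $\sigma(F)$. Composing $\iota$ with this automorphism gives a comparison isomorphism for which $\iota\mu_\sigma=\mu'$.
\end{proof}

\subsection{Proof of Theorem \ref{thm-main}}
We may assume $J^-\ne0$. Write $\pi_f=\pi_v\otimes\pi'$, and fix a nonzero $u'\in\pi'$. By Lemma \ref{lem-reduce}, we may apply Section \ref{sec-local} with a subgroup $K^p$ that fixes $u'$. Put $r=\rk\pi_\sigma$. We view elements of $\Sym(J^+)$ as polynomials on $J^-$.

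\begin{lem}\label{lem-nilp}
An element $P\in\Sym(J^+)$ acts nilpotently on $\pi_\infty$ if and only if it vanishes on $J^-_{\le r}$.
\end{lem}

\begin{proof}
By the Nullstellensatz, $P$ acts nilpotently exactly when it vanishes on the image of $\fp^-_{\sigma,\le r}$ under the projection $\fp_\sigma^-\to J^-$. This projection is $Z\mapsto\lim_{t\to0}t^\kappa\Ad(\nu(t))Z$. The variety $\fp^-_{\sigma,\le r}$ is a closed cone stable under $\nu$, so its image is $J^-_{\le r}$.
\end{proof}

\begin{prop}\label{prop-key}
An element $P\in\Sym(J^+)$ acts nilpotently on $\pi_\infty$ if and only if $P(\Omega^*Y_J)=0$ for all $Y\in\spec_N\pi_v$.
\end{prop}

\begin{proof}
On $\cO(B_n)$, each partial derivative has norm at most a constant times $|p|^{bn}$. So for $Y$ in a fixed bounded subset of $\fn^-$,
\begin{equation}\label{eq-symbol}
\bigl\|P(\Omega^*Y_J+\partial)-P(\Omega^*Y_J)\bigr\|\le c\,|p|^{bn}\qquad\text{on }\cO(B_n),
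\end{equation}
with $c$ independent of $n$ and $Y$.

Suppose first that $P$ acts nilpotently. Replacing it by a power, we may assume $P\pi_\infty=0$. Let $Y\in\spec_N\pi_v$ and $n\ge0$. By Lemma \ref{lem-spec}, $\pi_v$ has a nonzero $(\Lambda_n,\psi_Y)$-eigenvector $u$. A nonzero automorphic form restricts to a nonzero real analytic function on the connected group $G_\infty$, so one of its derivatives at $1$ is nonzero. Hence there is $\phi\in\pi_\infty\otimes u\otimes u'$ with $\phi(1)\ne0$.

By Theorem \ref{thm-exp}(1) and (2), $g_{n,Y}(\phi)$ is a nonzero element of $\cO(B_n)$ killed by $P(\Omega^*Y_J+\partial)$. So \eqref{eq-symbol} gives $|P(\Omega^*Y_J)|\le c|p|^{bn}$. As $n$ is arbitrary, $P(\Omega^*Y_J)=0$.

Conversely, suppose $P(\Omega^*Y_J)=0$ on $\spec_N\pi_v$. Let $A$ be as in Theorem \ref{thm-exp}(3), and choose $k$ with $A|p|^{bk}<1$. Let $\phi=w\otimes u\otimes u'$ with $w\in W$ and $u\in\pi_v$. The vector $u$ is fixed by some lattice $\Lambda'\subset\Lambda$. For every $n$, the characters $\psi_Y$ that appear in \eqref{eq-expansion} are trivial on $\Lambda'$. So the exponents $Y$ lie in a bounded set independent of $n$. By Theorem \ref{thm-exp} and \eqref{eq-symbol},
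\[
|(P^k\phi)(1)|=\Bigl|\sum_Y\bigl(P(\Omega^*Y_J+\partial)^kg_{n,Y}(\phi)\bigr)(0)\Bigr|\le c^kc_\phi\bigl(A|p|^{bk}\bigr)^n .
\]
Letting $n\to\infty$, we find $(P^k\phi)(1)=0$.

This holds for every $u\in\pi_v$, with the same $k$. So each form $P^kw\otimes u\otimes u'$ vanishes on $G(F)G(F_v)$. That set is dense in $G(\bA)$, because $\nu$ is nontrivial. Hence $P^kW=0$, and so $P^k\pi_\infty=0$.
\end{proof}

We can now finish the proof. Let $r'$ be the left side of the equality in Theorem \ref{thm-main}. By Proposition \ref{prop-coord}(2), $r'$ is also the largest rank of $\Omega^*Y_J$ for $Y\in\spec_N\pi_v$. By Lemma \ref{lem-nilp} and Proposition \ref{prop-key}, a polynomial vanishes at all these points if and only if it vanishes on $J^-_{\le r}$.

Applying this to the equations of $J^-_{\le r}$ gives $r'\le r$. Applying it to the equations of $J^-_{\le r'}$ gives $J^-_{\le r}\subset J^-_{\le r'}$. Since $r'$ is the rank of an element of $J^-$, it is the largest rank that occurs in $J^-_{\le r}$. \qed

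\section{Applications}\label{sec-appl}

\subsection{Ranks at different real places}

\begin{cor}\label{cor-real}
Suppose $G$ is not of type $D$. Let $\sigma,\sigma'\in\Sigma$ and $j=\min(\rho_\sigma,\rho_{\sigma'})$. Then every holomorphic automorphic representation $\pi$ satisfies
\[
\min(j,\rk\pi_\sigma)=\min(j,\rk\pi_{\sigma'}).
\]
\end{cor}

\begin{proof}
Choose a finite place $v$ at which $G$ splits. By Remark \ref{rmk-exist}, there is a subgroup $N\subset G(F_v)$ of both types $(\sigma,j)$ and $(\sigma',j)$, and the two notions of rank on $\fn^-$ agree. Both sides equal $\rk_N\pi_v$.
\end{proof}

\subsection{Wave-front sets and minimal representations}
Let $\WF(\pi_v)\subset\fg\otimes\Fb$ be the Zariski closure of the union of the nilpotent orbits that occur in the local character expansion of $\pi_v$. We call $\pi_v$ \emph{minimal} if $\WF(\pi_v)$ is the closure of the minimal nilpotent orbit. That orbit is $\iota\orb_{\sigma,1}$. Accordingly, we call $\pi_\sigma$ \emph{minimal} if it has rank one.

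\begin{cor}\label{cor-wf}
Suppose $G$ is not of type $D$, and let $v\nmid2$ be a finite place at which $G$ is quasi-split. Let $\pi$ be holomorphic, $\sigma\in\Sigma$, and $1\le s\le\rho_\sigma$. Then
\[
\iota\orb_{\sigma,s}\subset\WF(\pi_v)\quad\Longleftrightarrow\quad s\le\rk\pi_\sigma .
\]
If $G$ is of type $E_6$ or $E_7$, then $\pi_v$ is minimal if and only if $\pi_\sigma$ is minimal.
\end{cor}

\begin{proof}
By Remark \ref{rmk-exist}, there is a subgroup $N$ of type $(\sigma,s)$. By Corollary \ref{cor-howe}, we must show that $\iota\orb_{\sigma,s}\subset\WF(\pi_v)$ exactly when $\spec_N\pi_v$ contains an element of rank $s$. We use two results of Moeglin and Waldspurger \cite[I.11--I.12]{MW}. Let $\varpi$ be a uniformizer of $F_v$.
\begin{enumerate}
\item[(a)] If $\pi_v$ has a nonzero generalized Whittaker quotient attached to a nilpotent element $Y$, then $Y$ lies in the closure of an orbit that occurs in the character expansion.
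\item[(b)] Let $Y$ belong to an orbit that is maximal among those that occur. There is a lattice $\mathcal L\subset\fg\otimes F_v$ such that, for large $n$, the character $\exp X\mapsto\psi(\Tr\langle\varpi^{-2n}Y,X\rangle)$ of $\exp(\varpi^n\mathcal L)$ occurs in $\pi_v$.
\end{enumerate}

If $Y\in\fn^-$ has rank $s$, then $\nu$ is a Jacobson--Morozov cocharacter for $Y$. So $(\pi_v)_{N,\psi_Y}$ is the generalized Whittaker quotient attached to $Y$, and (a) gives one implication.

Conversely, suppose $\iota\orb_{\sigma,s}\subset\WF(\pi_v)$. Then $\iota\orb_{\sigma,s}$ lies in the Zariski closure of an orbit as in (b). The condition that the component in $\fn^-$ have rank $s$ is Zariski open, and it holds at some point of $\iota\orb_{\sigma,s}$. So it holds at some point $Y$ of that orbit. Restrict the character in (b) to $N\cap\exp(\varpi^n\mathcal L)$. By Lemma \ref{lem-spec}, there are $Y_n\in\spec_N\pi_v$ such that $\varpi^{2n}Y_n$ converges to the component of $Y$ in $\fn^-$. For large $n$, the element $Y_n$ has rank $s$.

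In types $E_6$ and $E_7$, the orbits $\orb_{\sigma,1}$ and $\orb_{\sigma,2}$ are $A_1$ and $2A_1$. Every nonzero nilpotent orbit other than $A_1$ contains $2A_1$ in its closure. This gives the last assertion.
\end{proof}

\subsection{Vanishing in singular weights}
In this last section, $G(F_\sigma)\cong\mathrm{SU}(a_+,a_-)$. A holomorphic form has \emph{scalar weight $r$ at $\sigma$} if its automorphy factor at $\sigma$ is $\det(CZ+D)^r$, in the usual matrix realization of the domain. Its weights at the other real places are arbitrary.

\begin{cor}\label{cor-vanish}
Suppose that $G(F_v)\cong\mathrm{SL}_m(D_v)$ at some finite place $v$, where $D_v$ is a central division algebra of index $d$ over $F_v$ and $m\ge2$. Put $j=\min(a_+,a_-,d\lfloor m/2\rfloor)$.
\begin{enumerate}
\item If $\pi$ is holomorphic and $\rk\pi_\sigma<j$, then $d$ divides $\rk\pi_\sigma$.
\item Suppose $G$ is anisotropic, $0<r<j$, and $d\nmid r$. Then every holomorphic automorphic form on $G$ with scalar weight $r$ at $\sigma$ is zero.
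\end{enumerate}
\end{cor}

\begin{proof}
Put $n=md$ and $k=d\lfloor m/2\rfloor$, and identify $G$ with $\mathrm{SL}_n$ over $\Fb$. Since $d\mid k$, the cocharacter $\nu(t)=\mathrm{diag}(t^{n-k}1_k,\,t^{-k}1_{n-k})$ is defined over $F_v$. The space $\fn^-\otimes\Fb$ consists of the $(n-k)\times k$ matrices. Elements of $\fn^-$ are matrices over $D_v$, so their ranks over $\Fb$ are divisible by $d$. Let $R$ be the largest matrix rank in $\spec_N\pi_v$.

After possibly exchanging $a_+$ and $a_-$, we may take $\mu'(t)=\mathrm{diag}(t1_{a_+},1_{a_-})$. Then $Y_J$ is a corner of $Y$ of size $\min(n-k,a_-)\times\min(k,a_+)$. The ranks that occur in $J^-$ are $0,\dots,j$. The Zariski closure of $\spec_N\pi_v$ is stable under $M_\nu(\Fb)$, so the largest rank of such a corner is $\min(R,j)$. Theorem \ref{thm-main} gives
\[
\min(R,j)=\min(\rk\pi_\sigma,j).
\]
If $\rk\pi_\sigma<j$, then $\rk\pi_\sigma=R$, which proves (1).

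For anisotropic $G$, the space of automorphic forms is semisimple. So a nonzero form as in (2) gives a holomorphic $\pi$ for which $\pi_\sigma$ is the irreducible lowest weight module of scalar weight $r$. For $r<\min(a_+,a_-)$, this module has rank $r$ \cite{FK}. This contradicts (1).
\end{proof}

\end{document}
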